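\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,stmaryrd}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\pA}{\mathsf A}
\newcommand{\pD}{\mathsf D}
\newcommand{\pF}{\mathsf F}
\newcommand{\pP}{\mathsf P}
\newcommand{\pT}{\mathsf T}
\newcommand{\SD}{$\llbracket SD\rrbracket$}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Imag}{Im}

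\begin{document}
\title[Shock Fronts Terminating a Supersonic Pocket]{On Transonic Shock
Fronts Terminating a Supersonic Pocket for Steady Euler Flows in an Almost
Flat Nozzle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct 2-D steady flows with a subsonic oncoming stream in which a
bounded supersonic pocket is terminated by a shock. The shock starts with
zero strength inside the pocket, meets the sonic line, and reaches the wall
at a right angle. For every $\gamma>1$ and every subsonic Mach number close
to one, we obtain an entropy solution of this kind for the full Euler
system, in an almost flat infinite nozzle and with uniform flow upstream.
For potential flow we show that every analytic shock-free flow with one
nondegenerate pocket, in a nozzle or past a closed profile, is a limit of
flows with such a shock. In both results the walls are of class $C^{1,1}$
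and are constructed together with the flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with 2-D steady flows of a polytropic gas in which a
transonic shock occurs although the oncoming stream is subsonic. A fast
subsonic stream in a slightly curved duct becomes supersonic in a bounded
region next to a wall, as described by Courant and Friedrichs in
\cite[p.~370]{CF}. The same happens on a wing. Experiments and computations
(see \cite{Fr47,MC}) show the following pattern:
\begin{enumerate}
\item The gas enters the supersonic pocket continuously, across a sonic line;
\item Compression waves focus inside the pocket, and a shock starts there
with zero strength;
\item The shock meets the sonic line, becomes transonic, and ends on the
wall at a right angle.
\end{enumerate}
Our goal is to prove that the equations of gas dynamics have exact
solutions with this structure.

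The existing theory of transonic shocks in nozzles treats a supersonic
inflow and a front that spans the nozzle. This is the setting of
Chen--Feldman \cite{CFe} for potential flow, and of Li--Xin--Yin \cite{LXY}
and Weng--Xin \cite{WeX} for Euler flows in divergent nozzles. It is also
the setting of Fang--Xin \cite{FX}, the starting point of the present work,
who located the front in an almost flat nozzle. In these works the
supersonic flow is found first, and the rest is a perturbation of a normal
shock with a uniformly subsonic state behind it. None of this is available
for a pocket. The supersonic and subsonic parts interact through a sonic
line, the front has a free end, and there is no background shock to perturb.

Shock-free pockets are known from the hodograph method. Frankl \cite{Fr47},
Guderley and Busemann argued that they are exceptional, and Morawetz
\cite{Mo} proved non-existence theorems for perturbed profiles. Frankl gave
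local examples with a shock that ends inside the flow \cite{Fr59}, and he
raised the problem of finding flows with shocks close to the continuous
ones \cite{Fr60}. The vanishing viscosity approach \cite{Mo85,CSW} aims at
weak solutions and does not describe their fronts. Wang--Xin \cite{WX}
constructed smooth transonic flows in de Laval nozzles. The closest rigorous
work that we know is that of Hu--Li \cite{HL1,HL2}, who constructed
supersonic-sonic patches as pieces of a pocket and noted that the complete
transonic flow remains open. To our knowledge, no complete flow with
properties (1)--(3) has been constructed before, for either the Euler system
or the potential equation.

We construct such flows for both models in Theorems \ref{tE} and \ref{tP}.
As in the classical constructions of shock-free flows, the wall is a
streamline of the solution and is not prescribed. We do not solve the direct
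problem for a given wall.

There are three main difficulties. The first is to follow the shock from its
birth across the sonic line, where its strength is comparable with the
distance to the sonic state. We start from an explicit folded solution of
the small disturbance equations, use the stream function as time, and
continue the shock by monotonicity estimates. The second is that this shock
is oblique, so that every streamline has a corner on it. We reparametrize
the hodograph plane by a holomorphic function that changes slowly over many
scales. This turns the front to the normal direction and creates no second
shock. The third is that for the Euler system the entropy produced at the
shock is carried across the sonic line, and the hodograph equation is no
longer linear. Here we use a right inverse for a mixed type operator which
needs only Lipschitz regularity across the streamlines.

Several of our tools come from earlier work. The birth of a shock from a
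cusp was studied in \cite{Leb,CD,CL,BDSV}, and our use of characteristic
coordinates at the tip follows Christodoulou--Lisibach \cite{CL}. The
gradient identities in Section 4 are those of Lax \cite{Lax}. The Lagrange
transformation is used as in \cite{Ch,FX}, and the appendix uses the
multiplier method of Friedrichs \cite{Fri}.

The paper is arranged as follows. Section 2 formulates the problem and
states the results. Section 3 treats the development of a shock from a fold.
Section 4 constructs the initial approximation, which solves the small
disturbance equations. Section 5 inserts it into a given shock-free
potential flow. Section 6 contains the nonlinear iteration for the Euler
system, and the appendix contains the linear theory used there.

\section{Formulations and Main Results}

\subsection{The flow pattern}
Let $z=(z_1,z_2)=z_1+iz_2$ be the position, $w=q(\cos\theta,\sin\theta)$
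the velocity and $M$ the Mach number. The steady Euler system is
\begin{equation}\label{euler}
\dv(\rho w)=0,\qquad \dv(\rho w\otimes w)+\nabla p=0,\qquad \dv(\rho Bw)=0,
\end{equation}
with $p=e^S\rho^\gamma/\gamma$ and
$B=\frac12q^2+\frac{\gamma p}{(\gamma-1)\rho}$. All our flows have
$B=\frac12+\frac1{\gamma-1}$, so the sonic state with $S=0$ is $\rho=q=1$.
In potential flow $S=0$, $\rho=\rho(q)$, and
\begin{equation}\label{pot}
\dv(\rho w)=0,\qquad \operatorname{curl}w=0 .
\end{equation}
Both systems are understood in the sense of distributions, and $w$ is
tangent to the walls.

\begin{defn}\label{def}
A flow in $\Omega$ has a \emph{terminal shock} if there is a $C^1$ arc
$\Gamma$, from a point $\pT\in\Omega$ to a point $\pF$ on a wall, with the
following properties.
\begin{enumerate}
\item The flow is continuous at $\pT$ and supersonic there. Away from $\pT$
it is locally Lipschitz in $\overline\Omega\setminus\Gamma$, up to each side
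of $\Gamma$.
\item The gas crosses $\Gamma\setminus\{\pT\}$ from a supersonic state, and
its pressure increases strictly. The arc $\Gamma$ is orthogonal to the wall
at $\pF$.
\item There is $\pP\in\Gamma$ such that the state behind the shock is
supersonic between $\pT$ and $\pP$, and subsonic from $\pP$ (excluded) to
$\pF$.
\item The sonic set is one arc, from a wall point $\pA$ upstream of $\pF$ to
$\pP$. The flow is supersonic in the bounded region enclosed by this arc,
the front $\pP\pF$ and the wall $\pF\pA$. It is subsonic elsewhere.
\end{enumerate}
\end{defn}

\subsection{Reformulation via the stream function}
Let $k=\gamma+1$ and let $\de>0$ be small. In this subsection and the next,
$O(\de)$ means $\de$ times a smooth function of $\de$ and the scaled states.

For potential flow we use the potential $\varphi$ and the stream function
$\psi$ as coordinates. System \eqref{pot} then says that the form
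\begin{equation}\label{dz}
dz=q^{-1}e^{i\theta}\,(d\varphi+i\rho^{-1}d\psi)
\end{equation}
is closed. Put $Q=\int_1^q\rho\,dq/q$ and $K(Q)=(M^2-1)/\rho^2=kQ+O(Q^2)$,
and scale
\begin{equation}\label{scale}
Q=\de u/k,\qquad\theta=\de^{3/2}v/k,\qquad\varphi=\de^{3/2}x,\qquad\psi=-\de t .
\end{equation}
Then $U=(u,v)$ satisfies
\begin{equation}\label{sys}
u_t+v_x=0,\qquad v_t+K_\de(u)u_x=0,\qquad K_\de(u)=\de^{-1}K(\de u/k)=u+O(\de).
\end{equation}
For $\de=0$ these are the small disturbance equations. The gas moves toward
increasing $x$, and $t$ increases toward the wall that carries the pocket.

On a front $dx=\si\,dt$ the quantity
$q^{-1}e^{i\theta}(\de^{1/2}\si-i/\rho)$ is continuous. Let $U_-$ be the
state on the left and $U_+$ the state on the right. Taking modulus and
argument gives
\begin{equation}\label{rh}
\si^2=\tfrac12(u_-+u_+)+O(\de),\qquad v_--v_+=\si(u_--u_+)(1+O(\de)).
\end{equation}
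The pressure increases if $u_->u_+$, and the shock is normal if $v_-=v_+$.

For the Euler system we use the Lagrange coordinates $(z_1,\psi)$, where
$d\psi=\rho w_1dz_2-\rho w_2dz_1$. Away from the front, \eqref{euler} is
equivalent to
\[
\pa_{z_1}w_2+\pa_\psi p=0,\qquad
\pa_{z_1}\frac1{\rho w_1}=\pa_\psi\frac{w_2}{w_1},\qquad \pa_{z_1}S=0 .
\]
Here we set $z_1=\de^{1/2}x$, $\psi=-t$, $p=1/\gamma-\de P/k$,
$w_2=\de^{3/2}V/k$ and $S=\de^2\Sigma$. Since
$\pa_p(\rho q)^{-1}=(1-M^2)/(\rho^2q^3)$, the system becomes
\begin{equation}\label{lag}
P_t+V_x=0,\qquad V_t+(P+\de A_1)P_x+\de A_2V_x+\de VA_3\Sigma_t=0,\qquad\Sigma_x=0,
\end{equation}
with $A_j$ smooth in $(P,V,\Sigma,\de)$. We still define $(u,v)$ by
\eqref{scale}, regarding $Q$ as the function of $p$ given by the case $S=0$.
Thus $(u,v)=(P,V)+O(\de)$ encodes $(p,\theta)$.

\subsection{Characteristics and Rankine--Hugoniot conditions}
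Let $u>0$ and $c=\sqrt u$. In both models the Mach lines satisfy
\begin{equation}\label{mach}
dx=\la\,dt,\quad dv+\hat c\,du=0;\qquad\qquad dx=\mu\,dt,\quad dv-\hat c\,du=0,
\end{equation}
where $\la$, $-\mu$ and $\hat c$ are all $c+O(\de)$. For $\Sigma=0$ the
Riemann invariants $r,s=v\pm\int_0^u\sqrt{K_\de}$ are constant on
$\la$-lines and $\mu$-lines respectively, and $\la_r>0$.

For the Euler system, let $\de^{1/2}\tilde\si$ be the cotangent of the angle
between the front and the incoming velocity. The oblique shock relations
\[
\frac{[p]}{p_-}=\frac{2\gamma}{k}\Big(\frac{M_-^2}{1+\de\tilde\si^2}-1\Big),\qquad
\tan(\theta_--\theta_+)=\frac{\de^{1/2}\tilde\si\,[p]}{\rho_-q_-^2-[p]}
\]
take the form \eqref{rh} with $\tilde\si$ in place of $\si$, and
$\si=\tilde\si+O(\de)$. The entropy jump is $\de^3(u_--u_+)^3$ times a smooth
positive function.

For $\de=0$, \eqref{rh} gives
\begin{equation}\label{rsig}
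r_-=v_++2\si(\si^2-u_+)+\tfrac23(2\si^2-u_+)^{3/2}.
\end{equation}
The $\si$-derivative of the right side is $2(\si+c_-)^2>0$. If $u_+<0$, the
right side takes every real value as $\si$ ranges over $\R$, and
$|\si|<c_-$. So in both models, for small $\de$ and on compact sets of
states, the jump conditions can be written
\begin{equation}\label{SV}
s_-=\cS(r_-,U_+),\qquad\si=\cV(r_-,U_+).
\end{equation}
The functions $\cS,\cV$ are smooth, also in $\de$. For weak shocks they have
the usual expansions
\begin{equation}\label{weak}
\cS=s_++O(|r_--r_+|^2),\qquad\cV=\tfrac12(\la_-+\la_+)+O(|r_--r_+|^2).
\end{equation}

\subsection{Main theorems and remarks}

\begin{thm}\label{tE}
Let $\gamma>1$. There are $\eps_*,C>0$ such that for every
$0<\eps<\eps_*$ there exist $f_0,f_1\in C^{1,1}(\R)$ with
\[
|f_0'|+|f_1'|\le C\eps^{3/2},\qquad|f_1-f_0-1|\le C\eps^2,
\]
and an entropy solution of the full Euler system \eqref{euler} in the nozzle
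$\{f_0(z_1)<z_2<f_1(z_1)\}$ which has a terminal shock. As $z_1\to-\infty$
it converges uniformly to a constant state of Mach number $1-\eps$. As
$z_1\to+\infty$ it converges to a parallel subsonic flow of constant
pressure. It is isentropic and irrotational except where the gas has crossed
the shock.
\end{thm}

For the second theorem, let $\Omega$ be a finite nozzle between two analytic
graphs, or the exterior of an analytic Jordan curve (a profile). Let $w^0$
be a solution of \eqref{pot} with the following properties.
\begin{itemize}
\item[(H1)] $w^0$ is analytic near $\overline\Omega$. In a nozzle,
$w_1^0>0$. Outside a profile, $\nabla w^0$ is bounded, $w^0$ has a subsonic
limit at infinity, and its zeros on the profile are nondegenerate.
\item[(H2)] The set $\{q\ge1\}$ is a closed Jordan region. It is bounded by
an arc of the wall, along which the gas moves from $\pA_0$ to $\pD$, and by
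a sonic arc on which $\nabla q\ne0$. The two arcs are transversal, and the
wall is convex with nonzero curvature at $\pD$.
\item[(H3)] Choose the axes so that $\theta(\pD)=0$ and the gas lies above
the wall at $\pD$. Then $0<\theta-\nu(q)\le\theta+\nu(q)<2\pi$ on
$\{q\ge1\}\setminus\{\pD\}$, where $\nu=\int_0^Q\sqrt K$ is the
Prandtl--Meyer function.
\end{itemize}

\begin{thm}\label{tP}
Assume {\rm(H1)--(H3)}. For every small $\de>0$ there are a domain
$\Omega_\de$ of the same kind, with $C^{1,1}$ walls, and a solution $w^\de$
of \eqref{pot} in $\Omega_\de$ which has a terminal shock. As $\de\to0$, the
walls converge in $C^1$ to those of $\Omega$, the shock shrinks to $\pD$,
and $\sup_{\Omega_\de}|w^\de-w^0|\to0$. Outside a profile, $w^\de$ and $w^0$
have the same limit at infinity.
\end{thm}

\begin{rem}
Condition (H3) reflects the monotonicity law of Nikolskii--Taganov
\cite{NT}. It holds for a small pocket on a strictly convex wall, because
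$\nu=O((q-1)^{3/2})$. For example, (H1)--(H3) hold for Ringleb's flow
$\psi=\sin\theta/q$ near a streamline whose maximal speed is slightly
above $1$. Theorem \ref{tP} does not require a small pocket or a nearly
sonic stream.
\end{rem}

\begin{rem}
The curvature of our wall may jump at $\pF$. On a smooth wall with nonzero
curvature one expects instead an unbounded pressure gradient at the foot of
the shock \cite{OZ}. We make no claim about uniqueness, or about stability
under changes of the wall.
\end{rem}

\section{The Development of a Shock Front from a Fold}

We regard $t$ as time. The state $U_+$ on the right of the front is given,
and the state on the left is unknown. In this section we subtract constants
so that $x=t=r=s=0$ at the tip $\pT$.

We assume that near $\pT$ an isentropic solution is given in the parametric
form $x=x^\circ(r,t)$, $s=s^\circ(r,t)$, so that $x^\circ_t=\la$ and
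$(\la-\mu)s^\circ_r=x^\circ_rs^\circ_t$. We assume that it \emph{folds} at
$\pT$:
\begin{equation}\label{fold}
x^\circ_r=\la_r(0)\,(t-3\tau r^2)+O(|r|^3+|rt|+t^2),\qquad\tau>0 .
\end{equation}
This means $x_r^\circ=x_{rr}^\circ=0>x^\circ_{rrr}$ at $\pT$. By the implicit
function theorem, nearby solutions fold at a nearby point. For $t>0$, $U_+$
denotes the right sheet ($r<0$, $x^\circ_r<0$), continued as a smooth
function of $(x,t)$. The $\mu$-line $s=0$, $r\ge0$ lies on the left sheet.
We write it as $(x_0(r),t_0(r))$ and assume $t_0'>0$ for $r>0$. With
$k_0=\la_r/(\la-\mu)$ at $\pT$, we have $t_0'=3k_0\tau r^2+O(r^3)$.

\medskip
\textbf{The Free Boundary Problem \SD.} Find $x(\al,\be)$, $t(\al,\be)$ and
$Z(\be)$ for $0\le\be\le\al$ such that, with $(r,s)=(\al,Z(\be))$,
\[
x_\be=\la t_\be,\qquad x_\al=\mu t_\al,\qquad(x,t)(\al,0)=(x_0,t_0)(\al),
\]
and such that the front $(X,T)(\al)=(x,t)(\al,\al)$ satisfies
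\begin{equation}\label{front}
Z=\cS(\al,U_+(X,T))+E_1,\qquad X'=\si T',\qquad\si=\cV(\al,U_+(X,T))+E_2 .
\end{equation}
Here $E(\al)$ is given, with $E(0)=0$ and norm
$\|E\|=\operatorname{ess\,sup}(|E_1'|/\al+|E_2'|)$. It is zero except in
Section 6.
\medskip

Put $a=t_\al$ and $b=t_\be$. We call a solution \emph{regular up to time
$\bar t$} if the following holds until slightly after $\bar t$. The ratios
$a/\al^2$ and $b/\be$ lie between positive constants, and $Z'/\be$ is
bounded. For $\al>0$ the front lies in the domain of $U_+$, with
$u_->\max(u_+,0)$ and $\mu_-<\si<\la_-$.

On a level curve of $t$ we have $dx/d\al=-(\la-\mu)a$. So a regular solution
is a single-valued flow between the $\mu$-line and the front. It is locally
Lipschitz away from $\pT$, because
\[
r_x=-\frac1{(\la-\mu)a},\qquad s_x=\frac{Z'}{(\la-\mu)b}.
\]

\begin{lem}\label{sd}
{\rm(a)} For small $\|E\|$, problem \SD\ has a solution which is regular for
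a short time. It can be continued as long as the bounds and strict
inequalities in the definition of regularity do not degenerate.

{\rm(b)} Suppose that for $E=0$ this solution is regular up to time
$\bar t$. The same holds for all $C^6$-close data satisfying \eqref{weak}
and \eqref{fold}, and for all small $\|E\|$. The functions $a/\al^2$,
$b/\be$ and $Z'/\be$ change little in $L^\infty$. On the set of these $E$,
the solution is also continuous for uniform convergence of $E$.
\end{lem}

\begin{proof}
Eliminating $x$ gives $a_\be=b_\al=\Phi$, where
$\Phi=(\mu_sZ'a-\la_rb)/(\la-\mu)$. Hence
\begin{equation}\label{volt}
a=t_0'(\al)+\int_0^\be\Phi\,d\be',\qquad
b=T'(\be)-a(\be,\be)+\int_\be^\al\Phi\,d\al' .
\end{equation}
Near the tip let $R(\al)$ be the value of $r_+$ on the front, so that
$X=x^\circ(R,T)$ and $s_+=s^\circ(R,T)$. The condition $X'=\si T'$, read on
the two sides, is
\begin{equation}\label{ode}
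(\la_--\si)T'=(\la_--\mu_-)\,a(\al,\al),\qquad x^\circ_r(R,T)R'=(\si-\la_+)T' .
\end{equation}

Write $T=\tau\al^2\vartheta$, $R=-\al\varrho$ and
$y=(\vartheta-1,\varrho-1)$. Use the norm
$\|y\|=\operatorname{ess\,sup}_{(0,\al_0)}(|y|+\al|y'|)$. For small $y$,
define $Z$ by \eqref{front}. Since $s^\circ_r=O(\al^2)$ on the front,
\eqref{weak} gives $|Z'|\le C\al$. For small $\al_0$ the linear system
\eqref{volt} is solved by iteration in the class $|a|\le C\al^2$,
$|b|\le C\be$. Its solution satisfies
\begin{equation}\label{ab}
b=T'(\be)+O(\al\be),\qquad a=k_0\big(3\tau\al^2-T(\be)\big)+O(\al^3).
\end{equation}
By \eqref{weak}, both $\la_--\si$ and $\si-\la_+$ equal
$\frac12\la_r(0)\al\,(1+\varrho+O(\al+\|E\|))$. Thus \eqref{ode} becomes
\[
\al\vartheta'+2\vartheta=\frac{2(3-\vartheta)}{1+\varrho}+O(\al+\|E\|),\qquad
\al\varrho'+\varrho=\frac{3-\vartheta}{3\varrho^2-\vartheta}+O(\al+\|E\|).
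\]
The same computation for differences shows that the remainders are Lipschitz
in $y$, with constant $O(\al_0+\|E\|)$. So
\[
\al y'+\mathsf My=\mathsf N[y],\qquad
\mathsf M=\begin{pmatrix}3&1\\0&4\end{pmatrix},\qquad
|\mathsf N[y]|\le C(\|y\|^2+\al_0+\|E\|),
\]
and $\mathsf N$ has a small Lipschitz constant on a small ball. The map
$y\mapsto\int_0^1\varsigma^{\mathsf M-I}\mathsf N[y](\varsigma\al)\,d\varsigma$
is a contraction there, uniformly in the data. Its fixed point is regular by
\eqref{ab}, and it depends continuously on the data and on $E$.

For $\al\ge\al_0$ we take $(X,T)$ as unknowns. While $\la_--\si$ is bounded
below, \eqref{front} and the first equation of \eqref{ode} give $T',X',Z'$
as Lipschitz functions of $(\al,X,T,a(\al,\al),E,E')$. Together with
\eqref{volt} this is a Volterra system without singular coefficients. Picard
iteration and Gronwall's inequality give continuation, uniqueness and
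continuous dependence. Once $Z$ is known on $[0,\al_1]$, the linear system
\eqref{volt} extends the solution to $\al>\al_1$, $\be\le\al_1$.

Finally, let $E^n\to E$ uniformly, with $\|E^n\|$ small. The solutions obey
uniform weighted Lipschitz bounds. The equations of \SD\ are linear in the
derivatives, so every limit solves the problem for $E$. Its $y$ lies in the
same ball, and uniqueness gives the last assertion.
\end{proof}

\section{The Initial Approximation}

\subsection{An explicit folded flow}
For $\xi>0$ and $\eta<\xi$ let
\begin{equation}\label{model}
u=\xi\eta,\qquad v=\tfrac13(\xi^3+\eta^3),\qquad t=u-\xi,\qquad x=\tfrac12\eta^2-v .
\end{equation}
Then $du\wedge dx=dv\wedge dt$ and $dv\wedge dx=u\,du\wedge dt$, which is
\eqref{sys} with $\de=0$. Polynomial parametric solutions of this type are
classical; see the survey \cite{KC}. The pair $(\xi,\eta)$ is a smooth
function of $(u,v)$ on $\{u<0\}\cup\{u\ge0,\ s>0\}$, and
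$\xi(0,v)=(3\max(v,0))^{1/3}$.

We use only $t\le-1/3$. Each level curve of $t$ is parametrized by $\eta<1$,
with
\[
\xi=\frac{|t|}{1-\eta},\qquad\pa_\eta u>0,\qquad
\pa_\eta x=\frac{\eta(1-\eta)^5-|t|^3}{(1-\eta)^4}.
\]
The sonic line is $x=t^3/3$. The function $\eta(1-\eta)^5$ has a
nondegenerate maximum at $\eta=1/6$. So the flow is single-valued until it
folds at the point $\pT$ with
\[
t_\pT=-(5^5/6^6)^{1/3}=-0.4061\ldots,\quad x_\pT=-\tfrac{17}{648},\quad
r_\pT=\tfrac1{18},\quad s_\pT=\tfrac2{81}.
\]
For $u>0$ we have $\sqrt{3r}=\xi^{3/2}+\eta^{3/2}$ and
$\sqrt{3s}=\xi^{3/2}-\eta^{3/2}$. As a function of $(r,s)$, $t$ satisfies
\[
2c\,t_r=1-\sqrt{\eta/3r},\qquad 2c\,t_s=-1-\sqrt{\eta/3s}.
\]
Since $s_x=1/(2ct_s)$, the supersonic part of the right sheet has
\begin{equation}\label{signs}
u_x<0,\qquad r_x<0,\qquad-1<s_x<0 .
\end{equation}

On the $\mu$-line $s=s_\pT$, $r\ge r_\pT$, put $F=\sqrt c\;t_0'(r)$,
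$n=\sqrt\eta$ and $n_0=6^{-1/2}$. Then
\[
\sqrt{3r}=2n^3+4n_0^3,\qquad F=\frac{(n-n_0)^2(n+2n_0)}{2\sqrt c\,(n^3+2n_0^3)} .
\]
We have $\frac d{dn}\log\sqrt c\le1/n$, and so
$\frac d{dn}\log F\ge\frac2{n-n_0}-\frac4n\ge0$ for $n\le2n_0$. At $n=2n_0$
one finds $t=-\frac13(2/3)^{1/3}>-\frac13$, $r=\frac{50}{81}$ and
$F=\frac15(3/2)^{1/3}$. Therefore
\begin{equation}\label{F}
r<\tfrac23,\qquad F<\tfrac14,\qquad F'\ge0\qquad
\text{on this line, for }t\le-\tfrac13 .
\end{equation}

\subsection{The front crosses the sonic line}
For $\de=0$ put $g=1/(8c^{5/2})$ and $H=\sqrt c\,a$. The equations
$a_\be=b_\al=\Phi$ read $(\sqrt c\,a)_\be=-gb$ and $(\sqrt c\,b)_\al=gZ'a$.
Hence
\begin{equation}\label{lax}
H=F-\int g\,dt,\qquad
\sqrt c\,b=(\sqrt c\,b)_0\Big(1+2(\sqrt c\,s_x)_0\int g\,dt\Big).
\end{equation}
The first integral runs along a $\la$-line. The second runs along a
$\mu$-line, from any initial point marked $0$. Also
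$\sqrt c\,r_x=-1/(2H)$ and $\sqrt c\,s_x=Z'/(2\sqrt c\,b)$.

\begin{lem}\label{cross}
For the flow \eqref{model}, the front crosses the sonic line transversally
at a time $t_\pP<-1/3$, and the solution of \SD\ is regular up to that time.
\end{lem}

\begin{proof}
Consider an interval $[t_\pT,\bar t)$, $\bar t\le-1/3$, on which the
solution is regular and $u_+\ge0$. We show that nothing degenerates at
$\bar t$. Write $c=c_-$.

\emph{The states.} We have $c_+<\si<c$, so by \eqref{signs} both $r_+$ and
$s_+$ decrease along the front, while $r_-$ increases. Hence the strength is
bounded below away from $\pT$. The edge of the right sheet moves with speed
$c_+$, so the front cannot reach it. By \eqref{rh},
\[
r_--s_+=\tfrac23c^3+\big[\tfrac23u_+^{3/2}+\si(c^2-u_+)\big].
\]
At fixed $c$ the bracket has $u_+$-derivative $-(\si-c_+)^2/(2\si)$, so it is
at most $c^3/\sqrt2$. Since $r_--s_+\ge r_\pT-s_\pT=5/162$, we get $c>0.282$
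and $\si>0.199$. From \eqref{rsig}, $v_+>0$ and $r_-<2/3$ we get $c<1$.
Along $\mu$-lines $c$ increases, so $c>0.282$ in the whole region. As
$-\frac13-t_\pT<0.073$, we have $2\int g\,dt<1/2$ on every Mach line.

\emph{The $\mu$-lines.} Differentiating \eqref{rh} along the front and using
\eqref{sys} gives
\[
(c+\si)^3s_x^-=-(c-\si)^3r_x^-+2c\big[(5\si^2-c^2)s_x^+-(\si-c_+)^3u_x^+\big].
\]
Moreover $(c+\si)^3-2c(5\si^2-c^2)=(c-\si)(3c^2+6c\si-\si^2)\ge0$. With
\eqref{signs} and $r_x^-<0$ this yields $s_x^-\ge-1$. So the last factor in
\eqref{lax} exceeds $1/2$, and $\sqrt c\,s_x>-2$ in the whole region.

\emph{The $\la$-lines.} Since $H\le F<1/4$, we have $\sqrt c\,r_x<-2$, and
hence $u_x<0$. At fixed $t$, $c$ therefore increases with $\al$ and $g$
decreases. By \eqref{F} and \eqref{lax}, $H$ is nondecreasing in $\al$ at
fixed $t$. Along the front, \eqref{ode} now gives
\[
\frac{dH}{d\al}\ge-gT'=-\frac{2g\sqrt c}{c-\si}\,H .
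\]
So $H$ is bounded below away from $\pT$, first on the front and then
everywhere. On the front $b=a(c+\si)/(c-\si)$. The remaining bounds for $b$
and $Z'$ follow from $H\le F$, \eqref{front} and \eqref{lax}.

Thus the solution continues until $u_+=0$ or $t=-1/3$. At $t=-1/3$ we would
have $X>-\frac{17}{648}+0.199\cdot0.072>-\frac1{81}$, which is beyond the
sonic line. So the crossing occurs earlier. It is transversal because the
sonic line has speed $t^2<0.17$.
\end{proof}

\subsection{The hodograph equation near the sonic line}
In the variables $(u,v)$, system \eqref{sys} becomes
\begin{equation}\label{hod}
x_v=-t_u,\qquad x_u=-K_\de t_v,\qquad\text{so that}\qquad t_{uu}=K_\de t_{vv}.
\end{equation}
The Jacobian of $(x,t)$ is $t_u^2-K_\de t_v^2$. For $\de>0$ we take solutions
in $u<0$ to be $2\pi$-periodic in $\theta$. They are then functions on the
disc $|w|<1$, where the equation is elliptic with analytic coefficients. For
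bounded solutions the point $w=0$ is removable.

\begin{lem}\label{ext}
Let $K$ be holomorphic and bounded for $|u|<2$, with
$C^{-1}|u|\le-K(u)\le C|u|$ on $(-1,0)$. Let $e$ be continuous on
$[-1,0]\times[-1,1]$, with $|e|\le1$ and $e_{uu}=Ke_{vv}$ in the interior.
Suppose that $e(0,\cdot)$ extends holomorphically to $|v|<1$ with modulus at
most $1$. Then $e$ extends to a bounded holomorphic function near the
origin. The neighborhood and the bound depend only on the bounds for $K$.
\end{lem}

\begin{proof}
Subtract a Cauchy--Kovalevskaya solution and shrink the rectangle, so that
$e(0,\cdot)=0$. For a cut-off function $\chi$ that need not vanish on $u=0$,
testing with $\chi^2$ times truncations of $e$ gives
\[
\int\chi^2(e_u^2+|K|e_v^2)\le4\int(\chi_u^2+|K|\chi_v^2)e^2 .
\]
Take $\chi_u=0$ in a fixed strip along $u=0$. Then the right side is at most
$C\|\nabla\chi\|_\infty^2\int_{\operatorname{supp}\chi}|K|e^2$. Apply this to
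difference quotients in $v$ on $j$ nested rectangles. We get
$\|\pa_v^je_u\|_{L^2}\le C^{j+1}j!$ on a fixed smaller rectangle. The same
bound follows for $\pa_v^je$ and, by the equation, for $\pa_v^je_{uu}$. So
the Cauchy data on the lines $u=\text{const}<0$ are uniformly analytic.
Apply the Cauchy--Kovalevskaya theorem on a line close to $u=0$.
\end{proof}

Beyond the sonic line, \eqref{hod} is linear and strictly hyperbolic. So
solutions extend further, with continuous dependence in $C^\infty$, to all
$(r,s)$ such that the boundary values are analytic on $[s,r]$.

Put $N=|u|+|v|^{2/3}$. Let $e$ be a solution in $\{u<0\}$ for large $N$,
with $|e|\le CN^{1/2}$ and boundary values $0$ or $\xi(0,v)$ for
$N\le2\eps_0/\de$. The scaling $(u,v)\mapsto(Lu,L^{3/2}v)$ replaces $K_\de$
by $K_{L\de}$. So Lemma \ref{ext} and interior estimates give $\kappa_0>0$
such that, for large $N_0$ and small $\eps_0$,
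\begin{equation}\label{far}
|e|+N|e_u|+N^{3/2}|e_v|\le CN^{1/2}\quad\text{in }
\mathcal Z=\{N_0\le N\le\eps_0/\de,\ u\le\kappa_0|v|^{2/3}\}.
\end{equation}

We next construct the analogue of $\xi$ for $\de>0$. Fix $\theta_1<2\pi$.
Let $\Xi(Q,\theta)$ be the bounded solution of $\Xi_{QQ}=K\Xi_{\theta\theta}$
in $Q<0$ with the following boundary values. They equal $(3k\theta)^{1/3}$
on $[0,\theta_1]$, are smooth on $(0,2\pi)$, and vanish near $2\pi$. Put
$\xi_\de=\de^{-1/2}\Xi$.

\begin{lem}\label{xi}
We have $|\xi_\de|\le CN^{1/2}$. As $\de\to0$, $\xi_\de\to\xi$ locally
uniformly in $\{u\le0\}$, and in $C^\infty_{\rm loc}$ on
$\{u<0\}\cup\{u\ge0,\ s>0\}$.
\end{lem}

\begin{proof}
Write $\Xi=\sum c_jf_j(Q)e^{ij\theta}$, with $|c_j|\le C|j|^{-4/3}$ for
$j\neq0$. Here $f_j$ is the bounded solution of $f''=j^2|K|f$ with $f(0)=1$.
It is positive, nondecreasing and convex. So $f_j'(0)\le1/l+Cj^2l^2$ for
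every $l>0$, and $0\le1-f_j\le\min(1,C|j|^{2/3}|Q|)$. Summation gives
$|\xi_\de(u,v)-\xi_\de(0,v)|\le C|u|^{1/2}$.

By Lemma \ref{ext} the family is precompact. The difference $e$ between a
limit and $\xi$ vanishes on $u=0$ and is $O(N^{1/2})$. Lemma \ref{ext} at
scale $L$ gives $|e_u|\le CL^{-1/2}$ at any fixed point. Letting
$L\to\infty$ shows that $e=0$.
\end{proof}

\subsection{Turning the front to the normal direction}
A wall $t=t_*$ has no corner only if $\si(t_*)=0$. We now modify the
subsonic flow so that $\si$ changes sign.

For $u<0$ put $m=\sqrt{-K_\de}$ and $W=v+i\zeta$, with
$\zeta=\int_u^0m\,du$. Then \eqref{hod} takes the conformally invariant form
\begin{equation}\label{belt}
x_v=m\,t_\zeta,\qquad x_\zeta=-m\,t_v .
\end{equation}
Fix $t_1<-1/3$ slightly larger than $t_\pP$. The solution of Lemma
\ref{cross} is regular up to $t_1$, with $\si>0$. Its right state $W_1$ at
time $t_1$ has $u<0<v$. Choose a conformal coordinate $\om$, $|\om|<3$, on a
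small neighborhood of $W_1$ in $\{v>0\}$ on which \eqref{model} is a
diffeomorphism. Require that $\om(W_1)=0$, that $t=t_1$ on the real axis,
and that $t<t_1$ below it.

Let $\mathcal H\subset\{\Imag\om\ge0\}$ be a closed smooth Jordan region
that contains the upper half of the unit disc. Let $\mathcal D$ be the
region $u<0$ with $\mathcal H$ removed. On $\mathcal D$ define
\begin{equation}\label{G}
G(W)=W+\chi(\om)\Big(\frac{\ell}{\ell+i(\om-\om_0)}\Big)^{\kappa}.
\end{equation}
Here $\kappa,\ell>0$ and $\om_0\in\R$ are small, and $\chi$ is a real cut-off
function, supported in $|\om|<1$ and equal to $1$ for $|\om|\le1/2$. For
$\Imag\om\le0$ the power has modulus at most $1$ and imaginary part at most
$\pi\kappa/2$ in size. Its derivative is at most $\kappa/|\om-\om_0|$. So
for small $\kappa$ the values of $G$ on $|\om|\le1$ stay in a fixed compact
set of subsonic states. As $\ell\to0$, $G$ tends smoothly to the identity
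away from $\om_0$. At $\om_0$, however, it increases $v$ by $1$.

We assign the state $G(W)$ to the parameter $W$ and pull \eqref{belt} back
by $G$. This gives an equation $\dv(\mathbf A\nabla t)=0$, with $x$ the
conjugate function of $t$. Where $G$ is holomorphic, $\mathbf A=m(G)I$.
Elsewhere $G$ is close to the identity. Wherever $(x,t)$ is a local
diffeomorphism we obtain a solution of \eqref{sys}; at the isolated zeros of
$G'$ this follows by continuity.

Given a solution $t^\flat$ of \eqref{hod}, we seek $t=t^\flat+e$ with $e$
bounded and
\begin{equation}\label{e}
\dv(\mathbf A\nabla e)=-\dv\big((\mathbf A-mI)\nabla t^\flat\big)\ \text{ in }\mathcal D,
\qquad e=0\ \text{ on }\pa\mathcal H\cup\{u=0\}.
\end{equation}
The right side is supported in $|\om|<1$.

\begin{lem}\label{corr}
Problem \eqref{e} has a unique bounded solution. It satisfies
$|e|\le C\|t^\flat\|_{C^1(|\om|<1)}$, uniformly in $\de\ge0$, $\ell$ and
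$\om_0$. For fixed $\ell$ it is continuous in $(\de,\om_0,t^\flat)$. As
$\ell\to0$ it tends to zero, uniformly in $\om_0$. These limits hold in
$C^\infty_{\rm loc}$ on $\overline{\mathcal D}\setminus\{\om_0\}$ and for the
continuation to $u\ge0$.
\end{lem}

\begin{proof}
Solve with zero data on bounded subdomains that exhaust $\mathcal D$ and
have $\pa\mathcal H$ as inner boundary. The energy is bounded by
$C\|(\mathbf A-mI)\nabla t^\flat\|_{L^2}^2$. Poincar\'e's inequality and De
Giorgi's estimate bound $|e|$ near $\mathcal H\cup\{|\om|\le1\}$ by
$C\|(\mathbf A-mI)\nabla t^\flat\|_{L^4}$. This norm tends to zero with
$\ell$. The maximum principle gives the same bound everywhere, and $|u|$ is
a barrier at $u=0$. This proves existence.

Uniqueness follows from the maximum principle. For $\de=0$ we use the
barrier $\xi(u,v)+\xi(u,-v)$, which tends to infinity with $N$. The limits
follow from uniqueness, Schauder estimates and Lemma \ref{ext}.
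\end{proof}

\begin{prop}\label{core}
Let $\de=0$ and $t^\flat=u-\xi$. There are $\kappa,\ell,\om_0$ and times
$t_2<t_3<t_1$ for which the modified flow has the following properties.
\begin{enumerate}
\item Each level set $t=\text{\rm const}<t_1$ is one curve. On it $x$ has
nonvanishing derivative, apart from one fold close to that of \eqref{model}.
\item The solution of \SD\ is regular up to $t_3$, and
$\si(t_2)>0>\si(t_3)$.
\item The front crosses the sonic line once, transversally, at a point $\pP$
before time $t_2$. Afterwards it stays in $x>x_\pP$.
\end{enumerate}
\end{prop}

\begin{proof}
The constants $C$ do not depend on $\kappa,\ell,\om_0,t_2$.

\emph{Step 1: the flow near $\om_0$.} On the lower half of $|\om|\le1/2$ put
$f=x+i(t-t_1)$. It is real on the diameter, so we extend it by
$f(\bar\om)=\overline{f(\om)}$ and extend $m(G)$ evenly. Then $f$ is
quasiregular with uniformly bounded distortion. For small $\ell$ it is
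injective on the circle $|\om|=1/2$, by Lemma \ref{corr}. By the argument
principle it is quasiconformal in the disc. As $\ell\to0$ it converges
uniformly to the corresponding map for \eqref{model}.

We use two standard facts \cite{AIM}. Quasiconformal maps of a disc into
$\mathbb C$, with bounded distortion and normalized at two points, form a
compact family. An injective solution of a linear Beltrami equation with
H\"older coefficients is $C^1$ and has nonzero Jacobian.

Let $d=|\om-\om_0|$ be small and apply these facts to
\[
\om'\mapsto\frac{f(\om+d\om')-f(\om)}{|f(\om_0)-f(\om)|},\qquad|\om'|<2 .
\]
On $|\om'|<1/2$ the coefficients are uniformly Lipschitz, so the family is
compact in $C^1$ near $0$. Hence $|Df(\om)^{-1}|\le Cd/|f(\om)-f(\om_0)|$.
Since $|dG/d\om|\le C+\kappa/d$ and $|f(\om)-f(\om_0)|\ge t_1-t$,
\begin{equation}\label{slow}
|\nabla_{x,t}U_+|\le\frac{C\kappa}{t_1-t}\qquad\text{for }|\om-\om_0|\le\kappa .
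\end{equation}

Assertion (1) follows. Near $\om_0$ the map $f$ is a diffeomorphism. For
large $N$, \eqref{far} shows, uniformly in $\ell$, that $t_u$ and the
Jacobian are close to $1$. On the remaining compact set the flow tends
smoothly to \eqref{model}.

\emph{Step 2: the front exists until $t_1$.} Choose first $\kappa$, then
$t_1-t_2$ and an interval $|\om_0|\le\eps_1$, and finally $\ell$, all small.
By Lemma \ref{sd} the solution is regular up to $t_2$ and close to that of
Lemma \ref{cross}.

For $t\ge t_2$, $r_-$ is bounded and $U_+$ lies in a compact subsonic set.
By \eqref{rsig}, $|\si|\le C$ and $c_--|\si|\ge1/C$. So the front stays in
$x>x_\pP$ and in the region where \eqref{slow} holds. Since $c$ increases
along $\mu$-lines, $g\le C$. By \eqref{lax}, $H$ decreases by at most
$C(t_1-t_2)$, and so $H\ge1/C$ for $t\ge t_2$.

Differentiating \eqref{SV} along the front now gives
$|s_x^-|\le C+C\kappa/(t_1-t)$. On the line $t=t_2$ we have $|s_x|\le C$. So
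on every $\mu$-line the last factor in \eqref{lax} is at least
\[
1-C(t_1-t_2)-C\kappa>\tfrac12
\]
until time $t_1$. Thus the solution is regular up to every time less than
$t_1$.

\emph{Step 3: the choice of $\om_0$.} Since $|\si|\le C$, the front has a
limiting position $X_1$ at time $t_1$. By Lemma \ref{sd} and the same bound,
$X_1$ is continuous in $\om_0$. As $\ell\to0$ it tends to its unmodified
value, uniformly in $\om_0$. That value corresponds to $\om=0$. So
$X_1-f(\om_0)$ has opposite signs at $\om_0=\pm\eps_1$, and we choose
$\om_0$ with $X_1=f(\om_0)$.

By \eqref{G}, $v_+>1>r_-$ on the front for $t$ near $t_1$. Then \eqref{rsig}
forces $\si<0$, and we take such a time as $t_3$.
\end{proof}

From now on $\kappa,\ell,\om_0,t_2,t_3$ are fixed.

\section{Potential Flows near a Shock-Free Flow}

\begin{proof}[Proof of Theorem \ref{tP}]
\emph{Step 1: the hodograph solution.} Normalize the potential and stream
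function of $w^0$ by $\varphi^0=\psi^0=0$ at $\pD$. By (H2), $\theta_\varphi<0$
and $Q_\varphi<0$ there. So the hodograph map is invertible near $\pD$, and
$\psi^0(Q,\theta)$ satisfies $\psi^0_Q<0<\psi^0_\theta$ at the origin. After
a dilation, $\psi^0_Q=-k$. By (H3) we can choose $\theta_1$ larger than
$\theta+\nu$ on the pocket.

Let $t_*\in[t_2,t_3]$ be a parameter, and put
\[
\dot\psi=\de^{1/2}\Xi-\de e+\psi^{\rm r},\qquad
t^\flat=-\de^{-1}(\psi^0+\psi^{\rm r})-\xi_\de ,
\]
where $e$ solves \eqref{e} for this $t^\flat$. The function $\psi^{\rm r}$ is
a combination of the Chaplygin solutions $1$, $f_1\cos\theta$,
$f_1\sin\theta$ and $f_2\cos2\theta$. Here $f_j$ is as in Lemma \ref{xi} and
behaves like $q^j$ at $w=0$. We determine the four coefficients by
\begin{equation}\label{close}
\psi^{\rm r}(w^0(\pD))=0,\qquad\dot\psi(0)=-\de t_*,\qquad\nabla_w\dot\psi(0)=0 .
\end{equation}
Without the term $\de e$ this linear system is invertible. Under the first
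condition, the dependence of $\de e$ on the coefficients has norm $O(\de)$,
by Lemma \ref{corr}. So \eqref{close} has a unique solution. It is
$O(\de^{1/2})$ and continuous in $t_*$.

The new stream function is $\psi^0+\dot\psi=-\de(t^\flat+e)$.

\emph{Step 2: the flow near $\pD$.} We have
$-\de^{-1}(\psi^0+\psi^{\rm r})\to u$. By Lemmas \ref{xi} and \ref{corr}, on
$\{N\le2N_0,\ t\le t_3\}$ and slightly beyond, the parametrized flow
converges smoothly to that of Proposition \ref{core}. By Lemma \ref{sd}, the
conclusions of that proposition persist for small $\de$.

In the zone $\mathcal Z$, \eqref{far} and Taylor's formula give
\[
N^{-1}|t-u|+|t_u-1|+N^{1/2}|t_v|\le C\big(N_0^{-1/2}+\eps_0^{1/2}+\de^{1/2}\big).
\]
We fix $N_0$ large and $\eps_0$ small. Then the level curves
$t=\text{const}\le t_3$ continue through $\mathcal Z$ as graphs over $v$, and
$x$ is strictly monotone on them. On the axis $u=0$ we have $t_v<0$ for
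$v>0$, and $t\ge0>t_*$ for $v\le0$. So the sonic line continues upstream as
one arc, and the line $t=t_*$ stays subsonic behind the shock.

We remove the fold and insert the solution of \SD. This gives a
single-valued weak solution for $t\le t_*$ in a fixed neighborhood of the
origin of the $(\varphi,\psi)$-plane. Its velocity is close to $w^0(\pD)$, so
\eqref{dz} maps it to the $z$-plane by a bi-Lipschitz map.

\emph{Step 3: the flow away from $\pD$.} Let $\dot\varphi$ be conjugate to
$\dot\psi$, and define $\dot z(w)$ by \eqref{dz} with
$(\dot\varphi,\dot\psi)$. Its domain is the union of $\{|w|<1\}$ and the
characteristic triangle over $(0,\theta_1)$, with a small neighborhood of
$w^0(\pD)$ removed. By \eqref{close}, $d\dot z$ is bounded at $w=0$. So
$\dot z$ is single-valued, and it is analytic at $w=0$ by ellipticity.

By (H1) and (H3), the values of $w^0$ away from $\pD$ lie in a compact subset
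of this domain. There $\dot z=O(\de^{1/2})$ with all derivatives. Hence
$z'=z+\dot z(w^0(z))$ is a diffeomorphism close to the identity. Put
$w^\de(z')=w^0(z)$. Since \eqref{dz} is linear in $(z,\varphi,\psi)$, this is
a solution of \eqref{pot} with stream function $\psi^0+\dot\psi(w^0)$. With
matching constants of integration, it agrees with the flow of Step 2 on the
overlap. The limit at infinity is unchanged.

\emph{Step 4: the wall.} The level set $\psi=-\de t_*$ contains a curve
close to the old wall. At a stagnation point on the profile, \eqref{close}
shows that $\psi^0+\dot\psi(w^0)$ still has a nondegenerate saddle, at
exactly this level. By the Morse lemma the curve is smooth there. For a
nozzle, the second wall is a nearby regular level curve.

The speed $\si(t_*)$ of the flow with parameter $t_*$ is continuous in
$t_*$. It is positive at $t_2$ and negative at $t_3$. Choose $t_*$ with
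$\si(t_*)=0$. Then the shock is normal at the wall, and $\theta$ is Lipschitz
along the wall. So the wall is $C^{1,1}$. Away from $\pD$, the sonic arc and
its transversal end persist by (H2). All parts of Definition \ref{def} and
the stated limits follow.
\end{proof}

\section{The Nonlinear Iteration for the Euler System}

\subsection{A small disturbance flow in an infinite strip}

\begin{lem}\label{strip}
The small disturbance equations have a folded solution on a neighborhood of
a strip $\R\times[t_4,t_3]$ with properties {\rm(2)} and {\rm(3)} of
Proposition \ref{core}. It has one sonic arc, which is transversal to the
lines $t=t_*\in[t_2,t_3]$ at its upstream end. In the supersonic part,
$(x,t)$ is a function of $(u,v)$, and $t_u>0$ on the sonic arc. As
$x\to\pm\infty$ the solution converges exponentially, with all derivatives,
to constant subsonic states.
\end{lem}

\begin{proof}
We first construct a shock-free flow. On $(-1,0)\times(-2,2)$ let $t'$ be
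the bounded solution of $t_{uu}=ut_{vv}$ which equals $-1$ on $u=-1$ and $0$
on the other sides. Comparison with a separated solution $f(u)\cos(\pi v/4)$
gives $t'_u>0$ on $u=0$, $|v|<2$. By Lemma \ref{ext}, $t'$ continues across
this side. For small $\eps_2>0$ consider the solution
\[
t=t'+\eps_2(v^2+\tfrac13u^3-1)
\]
and its levels $l\in[-3/4,\eps_2/2]$. These avoid the open sides $v=\pm2$ and
$u=-1$. They reach $u\ge0$ only in a thin layer over $|v|<3/2$, where $t_u$
and the Jacobian are positive.

In the rectangle the set $\{t<l\}$ is connected, by the maximum principle
and because $t\le-\eps_2$ on $v=0$. A critical point at level $l$ would
therefore give a closed curve in $\{t\le l\}$ around points with $t>l$. This
is impossible.

Near a corner $(-1,\pm2)$, use polar coordinates $(d,\phi)$ in the
$W$-plane, with $\phi=0$ on $v=\pm2$. The function $t'+2\phi/\pi$ has zero
boundary values and a source $O(1/d)$. So it is $O(d^{1/2})$, with the
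corresponding bounds for derivatives, and $x$ is a nonzero multiple of
$\log d$ up to a bounded term. Thus each level set is one curve joining the
two corners, and $x$ runs monotonically through $\R$ on it. We obtain a flow
in a strip, with exponential convergence at both ends.

Take $t=0$ and $t=-1/2$ as walls. The pocket lies over $|v|\le1$ and has
$u\le C\eps_2(1-v^2)$. So the analogues of (H2) and (H3) hold, with $\pD$ at
$v=-1$. Now apply Steps 1--3 of Section 5 to the small disturbance equations
themselves, with one fixed small value of the parameter. Here $K(Q)=Q$,
$k=1$, $\xi_\de=\xi$ and $\psi^{\rm r}=0$, and $z$ is replaced by
$(\varphi,\psi)$. In the scaled variables this is the required flow.
\end{proof}

We fix this flow and call it $\bar U=(\bar u,\bar v)$. We subtract a
constant so that $\bar v\to0$ as $x\to+\infty$. From now on $\de$ is the
parameter in \eqref{lag}, and constants may depend on $\bar U$.

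For small $d>0$, let $\mathcal K$ be the closure of the part of the flow in
the strip where $\bar u\le d$. Let $\cN$ be a thin neighborhood of
$\mathcal K$, to which $\bar U$ is continued analytically across the front.
In $\cN$ the sonic line is a graph $t=t_s(x)$, on which $\bar u_t=1/t_u>0$.
At both ends we continue this graph outside $\cN$, steeply to a level beyond
$t_3$ and then horizontally. At $\pP$ this is possible because the front
stays in $x>x_\pP$. Extending the positive function $\bar u/(t-t_s)$, we
obtain a coefficient on a wider strip which satisfies the hypotheses of the
appendix.

\subsection{The iteration scheme}
Let $\mathcal C$ be the set of triples $(\Sigma,\hat t,E)$ such that
\[
\Sigma=0\text{ on }(-\infty,0],\quad\operatorname{Lip}\Sigma\le1,\quad
|\hat t-t_\pT|\le\de^{1/2},\quad\|E\|\le\de^{1/2}.
\]
Here $\pT$ is the tip of $\bar U$. The functions $\Sigma$ and $E$ are
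considered on fixed bounded intervals, long enough to reach beyond time
$t_3$. The set $\mathcal C$ is convex and compact for uniform convergence.
Given a triple, we proceed in three steps.

\emph{Step 1: the subsonic region and the sonic line.} On $\cN$ let the
scaled entropy be $\Sigma(t-\hat t)$ for $x>x_\pT$ and $0$ for $x<x_\pT$.
Near $x=x_\pT$ the set $\cN$ contains only points with $t<t_\pT-1/C$. So this
function, still called $\Sigma$, satisfies $\Sigma_x=0$. With
$P=\bar u+h_x$ and $V=\bar v-h_t$, system \eqref{lag} becomes
\begin{equation}\label{h}
h_{tt}-(\bar uh_x)_x=(h_x+\de A_1)h_{xx}-\de A_2h_{xt}
+\de(A_1\bar u_x+A_2\bar v_x+VA_3\Sigma_t).
\end{equation}
Multiply the right side by a cut-off function supported in $\cN$ and equal
to $1$ near $\mathcal K$. Write the product as $Ah_{xx}+Bh_{xt}+f$. We solve
$h=\mathcal R(f+Ah_{xx}+Bh_{xt})$ by Lemma \ref{lin}, freezing $A,B,f$ at the
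previous iterate.

Suppose that $\|h\|_{12}$ and $\sup|h_{tt}|$ on the support of the cut-off
are at most $C_0\de$. The Moser inequalities in $x$ show that $A,B$ satisfy
\eqref{AB}. They also give $\|f\|_{Y^{12}}+\|f\|_\infty\le C\de$, with $C$
independent of $C_0$ for small $\de$. Here we use that $\bar U_x$ decays at
both ends and $\bar v$ decays downstream. By Lemma \ref{lin} and the
equation, the next iterate obeys the same bounds if $C_0$ is large. The
estimate for $j=1$ shows that the iteration contracts in $\|\cdot\|_1$ with
factor $C\de$.

We obtain a unique small solution. By compactness and uniqueness it is
continuous in $(\Sigma,\hat t)$, locally in $(x,t)$. Near $\mathcal K$ the
resulting state is $\bar U+O(\de)$ in the Lipschitz norm. Where $\Sigma$
vanishes, \eqref{h} gives the same bound in $C^8$.

\emph{Step 2: the supersonic region.} Label the supersonic points of the
folded flow $\bar U$ by $(y_1,y_2)=(\bar r,\bar s)$. Consider the labels with
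$\bar u\ge d$ and $t\le t_3$ that remain after the fold is removed. The
backward Mach lines from these points stay in this set until they reach the
line $\bar u=d$. Enlarge the set slightly, keeping this property.

On it we solve \eqref{mach} for $Y=(x,t,u,v)$:
\begin{equation}\label{can}
\pa_2x=\la\pa_2t,\quad\pa_2v+\hat c\,\pa_2u=0,\qquad
\pa_1x=\mu\pa_1t,\quad\pa_1v-\hat c\,\pa_1u=0 .
\end{equation}
The Cauchy data on $\bar u=d$ come from Step 1. The scaled entropy is taken
to be a function of $t$ with Lipschitz constant at most $1$.

Cross differentiation gives a semilinear system for $\pa_1\pa_2Y$. Its right
side differs by $O(\de)$ from that for $\de=0$. For smooth data, Picard
iteration and Gronwall's inequality give a solution on the whole set, within
$O(\de)$ in $C^1$ of the one given by $\bar U$. Lipschitz data are treated by
approximation, and so are the estimates below. The difference $\Delta$ of
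two Lipschitz solutions satisfies
\[
\pa_2(\Delta x-\la\Delta t)=O(|\Delta Y|)
\]
and three similar equations. This gives uniqueness and continuous dependence
in the uniform norm.

We solve \eqref{can} twice. First, let $Y^\circ$ be the solution with zero
entropy. For $y_2\ge s_\pT-1/C$ its Cauchy data come from the region where
$\Sigma=0$. So it is $O(\de)$-close to $\bar U$ in $C^8$ there, and it folds
at a time $\hat t^*=t_\pT+O(\de)$. Let $(y_1^*,y_2^*)$ be the label of this
tip. Second, let $\tilde Y$ be the solution with entropy
$\Sigma(t-\hat t^*)$. By uniqueness, $\tilde Y=Y^\circ$ for $t\le\hat t^*$.

We use $Y^\circ$ for $y_2\ge y_2^*$ and $\tilde Y$ for $y_1\le y_1^*$. Let
$\tilde U_+$ denote the state on the right given by $\tilde Y$ and by
Step 1.

\emph{Step 3: the front.} Let $U_+$ be the right sheet of $Y^\circ$ for $t$
near $t_\pT$, joined to $\bar U$ at later times by a fixed cut-off in $t$.
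Solve \SD\ for the Euler jump conditions, with the fold $Y^\circ$, this
$U_+$ and the given $E$. By Lemma \ref{sd} the solution is regular up to
$t_3$. Along its front define
\[
E^*=(\cS,\cV)(\al,\tilde U_+)-(\cS,\cV)(\al,U_+).
\]
Let $\de^2\Sigma^*(t-\hat t^*)$ be the entropy jump at time $t$ that belongs
to the pressures $u_-$ and $\tilde u_+$.

\begin{lem}\label{map}
For small $\de$, the map $(\Sigma,\hat t,E)\mapsto(\Sigma^*,\hat t^*,E^*)$
sends $\mathcal C$ continuously into itself.
\end{lem}

\begin{proof}
We show $\|E^*\|\le C\de$. Away from the tip this holds because
$\tilde U_+-U_+$ is $O(\de)$ in the Lipschitz norm.

Near the tip, normalize as in Section 3. Use coordinates $(y,t)$, where
$y\le0$ is the value of $r$ for $Y^\circ$ on the line $y_1=\text{const}$.
These are valid coordinates because $\pa_2t\ne0$. The functions
$\tilde r-y$ and $\tilde s-s^\circ$ vanish at $t=0$ and have Lipschitz
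constants $O(\de)$. Integrating $\tilde x_t=\la$ gives
\begin{equation}\label{tip}
|\tilde x-x^\circ|\le C\de t^2,\qquad|\nabla(\tilde x-x^\circ)|\le C\de t .
\end{equation}
Since $|\Sigma(t)|\le t$, the last equation of \eqref{can} reads
$\tilde s_y=\tilde x_y\tilde s_t/(\la-\mu)+O(\de t)$. Hence
\[
\tilde s_y-s^\circ_r=O(\de(t+y^2)).
\]

On the front, $R\approx-\al$, $T\approx\tau\al^2$, $R'=O(1)$, $T'=O(\al)$ and
$x^\circ_r\le-\al^2/C$. Define $\tilde R$ by
$\tilde x(\tilde R,T)=x^\circ(R,T)$. By \eqref{tip},
$\tilde R-R=O(\de\al^2)$. Differentiating the defining identity gives
$\tilde R'-R'=O(\de)$. Therefore
\[
(\tilde r_+-r_+)'=O(\de),\qquad(\tilde s_+-s_+)'=O(\de\al).
\]
With \eqref{weak}, this proves $\|E^*\|\le C\de$.

The entropy jump has $\al$-derivative $O(\de^3\al^2)$, and $T'\ge\al/C$. So
$\operatorname{Lip}\Sigma^*\le C\de$. Finally, each of the three steps is
continuous for uniform convergence; for Step 3 this is Lemma \ref{sd}(b).
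\end{proof}

\subsection{Proof of Theorem \ref{tE}}
By Schauder's theorem the map has a fixed point. There $\hat t=\hat t^*$, so
the flows of Steps 1 and 2 join continuously and have the same entropy.
Since $E=E^*$, the jump conditions \eqref{SV} hold with the true state
$\tilde U_+$. Since $\Sigma=\Sigma^*$, the entropy behind the front has its
Rankine--Hugoniot value. The Bernoulli constant is the same on both sides.
So all the jump conditions of \eqref{euler} hold, and $u_->\tilde u_+$.

The pieces cover each line $t=\text{const}$ exactly once. Near the tip this
follows from \eqref{fold}, \eqref{tip} and the regularity of the solution of
\SD. Elsewhere it follows from closeness to $\bar U$.

The jump $v_--\tilde v_+$ is positive at $t_2$ and negative at $t_3$. Choose
$t_*$ at which it vanishes, and take $t=t_*$ and $t=t_4$ as the walls. The
shock is normal at $t_*$, and $\theta$ is Lipschitz along both walls. Near
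the sonic line, $(M^2-1)/\de=\bar u+O(\de)$ in the Lipschitz norm. So the
sonic arc and its transversal intersections with the wall and the front
persist. This verifies Definition \ref{def}.

The form $dz_2=(w_2/w_1)dz_1+(\rho w_1)^{-1}d\psi$ is closed, also across the
front. It inverts the Lagrange transformation by a bi-Lipschitz map. The
walls are $C^{1,1}$ graphs with slope $O(\de^{3/2})$. Since
$\rho w_1=1+O(\de^2)$, their distance is $1+O(\de^2)$ after a dilation.

Finally, $\nabla h\to0$ uniformly as $|x|\to\infty$, which gives the two
limits. The upstream Mach number is a continuous function of $\de$, equal to
$1+\frac12\de\,\bar u(-\infty)+O(\de^2)$. So it takes every value $1-\eps$
with $\eps$ small, for some $\de$ comparable to $\eps$. \qed

\appendix
\section{A Linear Equation of Mixed Type}

The notation of this appendix is independent of the rest. Let
$\Pi=\R\times(t_a,t_b)$ and $a=(t-t_s(x))\tilde a$. Here $\tilde a$ is smooth
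and lies between positive constants, and $t_s$ is smooth, takes values in
$(t_a,t_b)$, and is constant near each end. We assume that $a_x$ decays
exponentially with all derivatives.

Let $\cN$ be an open set at positive distance from $\pa\Pi$ in which $a$ is
analytic, and let $\cN'\subset\cN$ be closed. Near each end both sets are
substrips, on which $a$ is uniformly negative. Put $Y^j=L^2_tH^j_x$ and
$\|h\|_j=\|\nabla h\|_{Y^j}+\|h_{tt}\|_{Y^{j-1}}$.

\begin{lem}\label{lin}
There is a linear operator $\mathcal R$ with
$\|\mathcal Rf\|_j\le C\|f\|_{Y^j}$ for $0\le j\le13$, such that
$h=\mathcal Rf$ solves $h_{tt}-(ah_x)_x=f$ on $\cN'$. Moreover, there is
$\eps>0$ with the following property. If
\begin{equation}\label{AB}
\|(A,B)\|_{W^{1,\infty}}+\|\pa_x(A,B)\|_{Y^{11}}\le\eps
\end{equation}
and $f\in Y^{12}$, then $h=\mathcal R(f+Ah_{xx}+Bh_{xt})$ has a solution with
$\|h\|_{12}\le C\|f\|_{Y^{12}}$. For any $f$, every solution with
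$\|h\|_{12}<\infty$ satisfies $\|h\|_1\le C\|f\|_{Y^1}$.
\end{lem}

\begin{proof}
\emph{Step 1: an auxiliary operator.} Fix $d>0$ so small that
$\cN\cap\{a\ge-2d\}$ is bounded. Take $\varpi(x)$ with $0\le\varpi'\le1$ and
$\varpi'$ compactly supported and equal to $1$ near this set. The
substitution $h=e^{\Lambda\varpi}g$ turns the operator on $\cN$ into
\[
Lg=g_{tt}-ag_{xx}-(2\Lambda\varkappa a+a_x)g_x-(n_0+\Lambda_1n)g,
\]
with $\varkappa=\varpi'$, $n=0$, and $n_0$ compactly supported in $x$.
Extend $\varkappa$ and $n$ to $\Pi$, with values in $[0,1]$ and independent
of $x$ near each end. Require $\varkappa=1$ on $\{a\ge-d\}$, and $n=1$ on
$\{a\ge-d\}$ for large $|x|$. We impose $g=0$ on $\pa\Pi$.

\emph{Step 2: the energy estimate.} Multiply $-Lg$ by
$\mathcal Mg=g_x+bg_t+\Lambda cg$, where $b=0$ near $\pa\Pi$, and integrate.
The terms quadratic in $\nabla g$ are
\[
\Lambda\big[cg_t^2+2\varkappa ab\,g_xg_t+(2\varkappa-c)ag_x^2\big]
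+\tfrac12b_tg_t^2-ab_xg_xg_t+\tfrac12\big(a_x+(ab)_t\big)g_x^2 .
\]
Take $b_0$ large. Let $0\le b\le b_0$ be a function of $a$, equal to $b_0$
near $a=0$ and supported in $|a|\le1/(8b_0^2)<d$. Let $c\in[1,3]$ be a
nonincreasing function of $a$, equal to $2-4b_0^2a$ on that interval and
constant for $a\le-d$.

The bracket is then at least $g_t^2+c_1a^2g_x^2$ with $c_1>0$. Near $a=0$,
the last coefficient is about $\frac12(a_x+b_0a_t)$, and $a_t>0$ there. So,
given $C_*$, we can choose $b_0$ and then $\Lambda$ such that the whole form
is at least $\frac\Lambda2g_t^2+C_*g_x^2$.

Each remaining term contains a factor $g$. Up to terms whose coefficients
vanish as $|x|\to\infty$, they add up to
\[
\int\big[\Lambda_1\big(\Lambda nc-\tfrac12(nb)_t\big)-\tfrac12\Lambda c_{tt}\big]g^2 .
\]
For large $|x|$ we have $n=1$ on the supports of $b$ and $c_{tt}$. So this
integrand is nonnegative there if $\Lambda$ and then $\Lambda_1$ are large.

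Let $\Theta=(1+\pa_x)^j(1+\varsigma\pa_x)^{-2}$, with $0\le j\le13$ and
$0\le\varsigma\le1$. Then $\Theta L\Theta^{-1}=L+\mathcal T\pa_x+\mathcal T_0$.
Both $\mathcal T$ and $\mathcal T_0$ are bounded on $L^2$, uniformly in
$\varsigma$, and each of their terms contains a decaying $x$-derivative of a
coefficient. The norm of $\mathcal T$ depends only on $a$. We take $C_*$
larger than this norm plus $2$, and $\Lambda$ large. With Poincar\'e's
inequality in $t$ we get
\begin{equation}\label{gard}
\|\Theta g\|_{H^1}^2\le-C\langle\Theta Lg,\mathcal M\Theta g\rangle
+C\|\Theta g\|_{L^2(|x|<C)}^2
\end{equation}
whenever $\Theta g\in H^2\cap H^1_0$. The same holds for $L^*$, with $g_x$
replaced by $-g_x$ in $\mathcal M$.

\emph{Step 3: the right inverse.} Let $\varsigma\to0$ in \eqref{gard}. We see
that $g,Lg\in Y^j$ and the boundary condition imply $\|g\|_j<\infty$, and
likewise for $L^*$. The last term in \eqref{gard} is compact. So $L$ is a
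Fredholm operator on $L^2$, with range $(\ker L^*)^\perp$.

No nonzero $g\in\ker L^*$ is supported in $\cN'$. Indeed, on $\cN$ the
function $e^{-\Lambda\varpi}g$ solves an equation with analytic coefficients.
By ellipticity it vanishes for large $|x|$, so its support is compact. The
lines $t=\text{const}$ are noncharacteristic. Holmgren's theorem at a point
of the support with maximal $t$ then gives $g=0$.

Hence finitely many $e_i\in C_c^\infty(\Pi\setminus\cN')$ span a complement
of the range. Let $g\perp\ker L$ solve $Lg=e^{-\Lambda\varpi}f+\sum c_ie_i$,
and put $\mathcal Rf=e^{\Lambda\varpi}g$. The bounds follow from
\eqref{gard} by induction on $j$.

\emph{Step 4: the perturbation.} Let $\mathcal P=A\pa_x^2+B\pa_x\pa_t$.
Integration by parts gives
$|\langle\mathcal Pg,\mathcal Mg\rangle|\le C\eps\|g\|_{H^1}^2$. For $j=1$
and $j=12$ we also have
\[
\|[(1+\pa_x)^j,\mathcal P]g\|_{L^2}+\|\mathcal Pg\|_{Y^{j-1}}\le C\eps\|g\|_j .
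\]
For $j=12$ this uses the Moser inequalities in $x$ and
$\|\pa_x\nabla g\|_\infty\le C\|g\|_{12}$. The weight $e^{\Lambda\varpi}$
adds only terms of lower order and size $O(\eps)$.

For a solution $h$, the bound for $\mathcal R$ at level $j-1$ gives
\[
\|g\|_{Y^j}+\sum|c_i|\le C\|f\|_{Y^j}+C\eps\|g\|_j .
\]
So \eqref{gard} and the equation give
$\|g\|_j\le C\|f\|_{Y^j}+C\eps^{1/2}\|g\|_j$, provided
$\|g\|_{j+1}<\infty$. For small $\eps$ this is the a priori estimate.

For existence take $f\in Y^{13}$, and replace $\mathcal P$ by
$\vartheta J\mathcal PJ$, where $0\le\vartheta\le1$ and
$J=(1-\varsigma^2\pa_x^2)^{-1}$. The equation is then a bounded linear
equation in the norm $\|\cdot\|_{12}$, and its solutions have
$\|g\|_{13}<\infty$. For smooth $\beta$ with bounded derivatives,
$\pa_x[J,\beta]$ is bounded on $L^2$ uniformly in $\varsigma$. So the a
priori estimate is uniform in $\vartheta$ and $\varsigma$. The method of
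continuity gives a solution for $\vartheta=1$. Let $\varsigma\to0$, and then
approximate $f$ in $Y^{12}$.
\end{proof}

\end{document}
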